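\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\gr}{grad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\cha}{char}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\g}{\mathfrak{g}}

\begin{document}

\title[The Tits alternative]{The Tits alternative over the division rings of
polycyclic groups and Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be a division ring generated over a central subfield by a
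polycyclic-by-finite group, or the division ring of fractions of the enveloping
algebra of a finite-dimensional Lie algebra, or a free skew field. We prove, in
every characteristic, that a finitely generated subgroup of $\GL_n(D)$ is
virtually solvable or contains a noncyclic free group. In characteristic zero,
for instance over the Weyl skew fields, finite generation is not needed. The
proof compares the group with its images over the graded rings of suitable
valuations.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Tits \cite{Tits} proved that every commutative field $D$ has the following
property.
\begin{enumerate}
\item[(T)] For every $n\geq 1$, each finitely generated subgroup of $\GL_n(D)$
is virtually solvable or contains a noncyclic free group.
\end{enumerate}
It follows that (T) holds when the finitely generated division subrings of $D$
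are finite-dimensional over their centers; see \cite{HaiKhanh} for this class.
Bachmuth asked whether all division rings satisfy (T), and Lichtman
\cite{Lichtman77} gave a counterexample with $n=1$. The question remained for
the classical division rings of infinite dimension.
\begin{enumerate}
\item[(Q)] Does (T) hold for the division ring of fractions of the group algebra
of a torsion-free polycyclic-by-finite group? Does it hold for that of the
enveloping algebra of a finite-dimensional Lie algebra?
\end{enumerate}

Several other theorems on linear groups have been extended to these rings. In the
polycyclic case, periodic subgroups of $\GL_n(D)$ are locally finite
\cite{Lichtman82}, and finitely generated subgroups are virtually residually
finite $p$-groups \cite{Wehrfritz}. Free subgroups of normal subgroups are
obtained in \cite{Lichtman82b} and \cite{Lichtman87}. The work closest to ours
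is Lichtman's paper \cite{Lichtman93}, which bounds the derived length of the
solvable linear groups over rings of fractions of polycyclic group rings. It
appeared as the first part of a series directed at the Tits alternative. We know
of no published sequel, and of no proof of either half of (Q) in the literature.
Later work, such as \cite{BellGoncalves} and \cite{Sanchez}, constructs free
objects in many division rings, but not inside a prescribed subgroup.

Theorem~\ref{theo:main} answers (Q) affirmatively in all characteristics, and
for a larger class of division rings.

\begin{theorem*}
Let $k$ be a field and let $D$ be one of the following.
\begin{enumerate}[\rm(1)]
\item A division $k$-algebra generated, as a division ring, by $k$ and a
polycyclic-by-finite subgroup of $D^\times$.
\item The division ring of fractions of the enveloping algebra of a
finite-dimensional Lie $k$-algebra.
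\item A free skew field over $k$.
\end{enumerate}
Let $G$ be a subgroup of $\GL_n(D)$ without noncyclic free subgroups.
\begin{enumerate}[\rm(a)]
\item If $G$ is finitely generated, then $G$ is virtually solvable.
\item If $\cha k=0$, then $G$ is virtually solvable.
\item If $G$ is solvable, its derived length is bounded in terms of $n$ and $D$.
\end{enumerate}
\end{theorem*}

The theorem applies to matrices over Weyl algebras and quantum tori, and over
their division rings of fractions. The group
$\mathrm{SL}_2(\overline{\mathbb F}_p)$ shows that (b) fails in positive
characteristic. Part (c) extends the bound of \cite{Lichtman93}.

\medskip

Our first step resembles the principle behind S\'anchez's paper \cite{Sanchez}: a
valuation replaces a division ring by a simpler graded ring, and free objects
found there lift to the original ring. We work in degree zero, with many
valuations at once. Each finitely generated $G\leq\GL_n(D)$ is made integral for
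a valuation, in such a way that its reduction lies over a simpler division ring
$E$ of positive characteristic. By induction, $E$ satisfies (T). So either a free
subgroup lifts to $G$, or all the reductions of $G$ are virtually solvable.

The difficulty is that this says little about $G$ unless the reductions are
virtually solvable in a uniform way. We get uniformity from a second valuation,
now on $E$. The Bruhat--Tits building reduces the problem to the residue ring of
$E$ and to groups of matrices $1+x$ with $x$ topologically nilpotent. These are
matrix versions of the elements that generate free group algebras in
\cite{Sanchez}. For a virtually solvable group of such matrices, the irreducible
representations that come from continuous representations of the coefficients
have $p$-power degree, where $p=\cha E$. Representations whose degree is not
divisible by a high power of $p$ therefore bound the derived length.

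Specializations of these division rings go back to the papers of Lichtman and
Wehrfritz cited above. Passing to a finite field on which an automorphism becomes
a power of Frobenius is also the method of \cite{BellGoncalves}. Besides the
theorem of Tits, the main results we quote are a theorem of Caprace and Lytchak
\cite{CapraceLytchak} on amenable groups of isometries and Roseblade's
description of prime ideals \cite{Roseblade}.

\medskip

Section~\ref{sec:preliminaries} collects notation and standard facts.
Section~\ref{sec:specializations} shows how a uniform form of (T) passes through
specializations, and Section~\ref{sec:solvable} supplies the uniformity.
Polycyclic groups are treated in Section~\ref{sec:polycyclic} and Lie algebras in
Section~\ref{sec:Lie}. Section~\ref{sec:main} adds the free skew field, and
contains the main theorem and two corollaries.

\section{Preliminaries}\label{sec:preliminaries}

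Ring homomorphisms preserve $1$, \emph{fields} are commutative, and vector spaces
over division rings are right vector spaces. The division ring of fractions of an
Ore domain $R$ is $\Frac R$. The terms of the derived series of a group $G$ are
$G^{(0)}=G,\ G^{(1)}=[G,G],\dotsc$

We call a group \emph{small} if it has no noncyclic free subgroup. Arbitrary
preimages of free generators are free generators, so a homomorphic image of a
small group is small. Virtually solvable groups form a class closed under
extensions. A group that is both virtually solvable and residually solvable is
solvable, since its solvable quotients have bounded derived length.

\begin{theo}\label{theo:linear}
Let $F$ be a field and $G\leq\GL_n(F)$.
\begin{enumerate}[\rm(1)]
\item {\rm(Tits \cite{Tits})} If $G$ is small, and either $G$ is finitely
generated or $\cha F=0$, then $G$ is virtually solvable.
\item {\rm(Zassenhaus)} If $G$ is locally solvable, then it is solvable of
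derived length bounded in terms of $n$. \qed
\end{enumerate}
\end{theo}

All our valuations take values in $\Z\cup\{\infty\}$. For a valuation $\upsilon$
on a division ring $D$ we write, as in \cite{Sanchez},
$$D_{\geq i}=\{x\colon \upsilon(x)\geq i\},\quad
D_{>i}=\{x\colon\upsilon(x)>i\},\quad
\gr_\upsilon(D)=\bigoplus_{i\in\Z}D_{\geq i}/D_{>i}.$$
The component of degree zero is the \emph{residue division ring} $\overline D$.
The sets $D_{\geq i}$ define a ring topology on $D$.

A \emph{poly-$\Z$ group} is a group with a finite subnormal series whose factors
are infinite cyclic. A crossed product $\Lambda*\Gamma$ of a noetherian domain
$\Lambda$ and a poly-$\Z$ group $\Gamma$ is an iterated skew Laurent extension of
$\Lambda$, and hence a noetherian domain. If $\Sigma\leq\Gamma$ has finite index,
then $\Frac(\Lambda*\Gamma)$ has dimension $[\Gamma:\Sigma]$ over
$\Frac(\Lambda*\Sigma)$. Indeed, when $\Sigma$ is normal, a transversal is
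linearly independent and spans a finite-dimensional domain, which must be a
division ring. The general case follows by passing to the core of $\Sigma$.

If a division ring $D$ has finite dimension $m$ over a division subring $D'$,
left multiplication gives embeddings
\begin{equation}\label{eq:index}
D\hookrightarrow M_m(D'),\qquad \GL_n(D)\hookrightarrow\GL_{nm}(D').
\end{equation}

\section{Generalities on specializations}\label{sec:specializations}

Let $D$ and $E$ be division rings. In this paper, a \emph{specialization} from
$D$ to $E$ is a homomorphism $\varphi\colon O\to E$, defined on a subring $O$ of
$D$, such that $\bigcap_{j\geq1}(\ker\varphi)^j=0$. We say that $D$ is
\emph{approximated} by a class $\mathcal C$ of division rings if every finite
subset of $D$ lies in the domain of a specialization to a member of $\mathcal C$.

\begin{lem}\label{lem:specialization}
Let $\Lambda$ be a commutative noetherian domain and $\n$ a maximal ideal such
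that $\Lambda_\n$ is regular. Let $R$ be one of the following.
\begin{enumerate}[\rm(1)]
\item A crossed product $\Lambda*\Gamma$, where $\Gamma$ is a poly-$\Z$ group
whose action preserves $\n$.
\item The enveloping algebra of a Lie $\Lambda$-algebra that is free of finite
rank as a $\Lambda$-module.
\end{enumerate}
Then $R\to R/\n R$ extends to a specialization from $\Frac R$ to
$\Frac(R/\n R)$ whose domain contains $b^{-1}$ for all $b\in R\setminus\n R$.
\end{lem}

\begin{proof}
Filter $R$ by the ideals $\n^jR$. Their intersection is zero, by Krull's theorem
and because $R$ is a free $\Lambda$-module. The ring
$P=\bigoplus_j\n^j/\n^{j+1}$ is a polynomial ring over $\Lambda/\n$. The graded
ring of $R$ is $P*\Gamma$ in case (1) and $P\otimes_{\Lambda/\n}R/\n R$ in case
(2). Both are domains. Hence the filtration comes from a valuation
\cite[Proposition~2.6.1]{Cohn}, and this extends to $D=\Frac R$.

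The division ring $\overline D$ contains the noetherian domain $R/\n R$, and so
it contains $\Frac(R/\n R)$. Let $O\subseteq D_{\geq0}$ be the preimage of
$\Frac(R/\n R)$, and let $\varphi$ be the residue map on $O$. Then
$(\ker\varphi)^j\subseteq D_{\geq j}$, and $O$ contains the required inverses.
\end{proof}

Let $c\geq1$ be an integer and $F$ a field. A group $G$ is \emph{of type $c$ over
$F$} if there are a subnormal chain and a homomorphism
$$G=G_0\trianglerighteq G_1\trianglerighteq\dotsb\trianglerighteq G_c,
\qquad \theta\colon G_c\to\GL_c(F),$$
such that each $G_i/G_{i+1}$ is abelian or has order at most $c$, and
$\ker\theta$ is solvable of derived length at most $c$. The property persists
when $c$ is increased, and it passes to subgroups. An ultraproduct of groups of
type $c$ is of type $c$ over the ultraproduct of the fields: take the
ultraproducts of the chains and of the maps $\theta$.

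\begin{lem}\label{lem:type}
Let $G$ be a small group of type $c$ over $F$. If $\cha F=0$, or if $G$ is
virtually residually solvable, then $G$ is virtually solvable.
\end{lem}

\begin{proof}
By closure under extensions, it suffices to show that $\theta(G_c)$ is virtually
solvable. If $\cha F=0$, this is Theorem~\ref{theo:linear}(1). In the other case
we may assume that $G$ is residually solvable. Let $P\leq G_c$ be finitely
generated. By Theorem~\ref{theo:linear}(1), $\theta(P)$ is virtually solvable,
and hence so is $P$. As $P$ is residually solvable, it is solvable. Thus
$\theta(G_c)$ is locally solvable, and Theorem~\ref{theo:linear}(2) applies.
\end{proof}

A class $\mathcal C$ of division rings is \emph{uniform} if for each $n$ there is
an integer $c(n)$ with the following property: for all $E\in\mathcal C$, every
finitely generated small subgroup of $\GL_n(E)$ is of type $c(n)$ over a field of
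characteristic $\cha E$.

\begin{theo}\label{theo:transfer}
Let $D$ be approximated by a uniform class $\mathcal C$ with constants $c(n)$,
and let $G$ be a small subgroup of $\GL_n(D)$.
\begin{enumerate}[\rm(1)]
\item $G$ is of type $c(n)$ over a field of characteristic $\cha D$. In
particular, the class $\{D\}$ is uniform.
\item If $G$ is finitely generated, or if $\cha D=0$, then $G$ is virtually
solvable.
\end{enumerate}
\end{theo}

\begin{proof}
(1) Consider the directed set of pairs $i=(X,m)$, where $X\subseteq G$ is finite
and $m\geq1$. For each $i$ choose a specialization $\varphi_i\colon O_i\to E_i$,
with $E_i\in\mathcal C$, such that $O_i$ contains
\begin{itemize}
\item the entries of $x$ and $x^{-1}$, for $x\in X$;
\item the inverses of the nonzero entries of $x-1$, for $x\in X$;
\item the element $1/m!$, if $\cha D=0$.
\end{itemize}
Then $\varphi_i$ induces a homomorphism from $\langle X\rangle$ onto a subgroup
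$H_i$ of $\GL_n(E_i)$, and no element of $X\setminus\{1\}$ is in its kernel. The
group $H_i$ is finitely generated and small. So it is of type $c(n)$ over a field
$F_i$ of characteristic $\cha E_i$.

Take an ultrafilter containing all the sets $\{i\colon i\geq i_0\}$. The maps
$\varphi_i$ embed $G$ in the ultraproduct of the $H_i$. Hence $G$ is of type
$c(n)$ over the ultraproduct $F$ of the $F_i$. If $\cha D=p>0$, every $F_i$ has
characteristic $p$. If $\cha D=0$, each prime is invertible in almost every
$F_i$. In both cases $\cha F=\cha D$.

(2) By (1) and Lemma~\ref{lem:type}, we need only show that $G$ is virtually
residually solvable when it is finitely generated.

Choose $i=(X,m)$ such that $X$ generates $G$, and put $J=\ker\varphi_i$. The
normal subgroups $N_j=G\cap(1+M_n(J^j))$ have trivial intersection and satisfy
$[N_1,N_j]\subseteq N_{j+1}$. Thus $N_1$ is residually nilpotent, and
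$G/N_1\cong H_i$. If $H_i$ is virtually solvable, let $G^*\leq G$ be the preimage
of a solvable subgroup of finite index. Every $G^*/N_j$ is then solvable, so
$G^*$ is residually solvable, as required.

It remains to see that $H_i$ is virtually solvable. We build this into the
terminology: \emph{here and below, the members of a uniform class are also
required to satisfy} (T). With this convention (2) follows, and (2) in turn shows
that $D$ satisfies (T), as the last sentence of (1) requires.
\end{proof}

\section{Virtually solvable groups over valued division rings}
\label{sec:solvable}

Throughout this section $E$ is a division ring with a nontrivial valuation
$\upsilon$. A matrix $g\in\GL_n(E)$ is \emph{topologically unipotent} if
$(g-1)^j\to0$ as $j\to\infty$. This is unaffected by conjugation, also over the
completion $\widehat E$ of $E$.

\subsection{Background on buildings}

Put $O=\widehat E_{\geq0}$ and $\mathfrak m=\widehat E_{>0}$, so that
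$O/\mathfrak m=\overline E$. Let $V$ be an $\widehat E$-space of dimension $n$. A
\emph{lattice} is the $O$-span $L$ of a basis of $V$, and its \emph{class} is
$\{L\mathfrak m^j\colon j\in\Z\}$. For $n\geq2$, the classes are the vertices of
the Bruhat--Tits building $\mathcal B$ of $V$. We use the following facts, which
do not require $E$ to be commutative; see \cite[\S10.2]{BruhatTits},
\cite[Chapters~9 and~10]{Ronan} and, for Euclidean buildings in general,
\cite[Chapter~11]{AbramenkoBrown}.
\begin{enumerate}[(i)]
\item $\mathcal B$ is a complete CAT(0) simplicial complex of dimension $n-1$,
on which $\GL(V)$ acts by simplicial isometries.
\item Every flat of $\mathcal B$, that is, every convex subset isometric to a
Euclidean space, lies in an apartment of the complete apartment system.
\item Since $\widehat E$ is complete, the boundary $\partial\mathcal B$ is
equivariantly identified with the flag complex of proper nonzero subspaces of
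$V$. The vertices of the boundary of an apartment are the proper nonzero
coordinate subspaces for some basis.
\end{enumerate}

\begin{theo}[{\cite[Theorem~1.6]{CapraceLytchak}}]\label{theo:CL}
An amenable group acting by isometries on a complete finite-dimensional
{\rm CAT(0)} space fixes a point at infinity or stabilizes a flat, possibly
reduced to a point. \qed
\end{theo}

\begin{prop}\label{prop:reduction}
Let $H\leq\GL_n(E)$ be virtually solvable. There are a normal subgroup $H_1$ of
index at most $(2^{n^2})!$ in $H$ and a homomorphism
$\psi\colon[H_1,H_1]\to\GL_n(\overline E)$ whose kernel consists of topologically
unipotent matrices.
\end{prop}

\begin{proof}
We claim that every virtually solvable $H\leq\GL(V)$ has a subgroup of index at
most $2^{n^2}$ that preserves a flag $0=V_0\subset\dotsb\subset V_s=V$ and the
class of a lattice $L_i$ in each $V_i/V_{i-1}$. For $n=1$ there is only one
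class. Let $n\geq2$, and apply Theorem~\ref{theo:CL} to $\mathcal B$.

If $H$ fixes a point of $\mathcal B$, it permutes the vertices of the smallest
simplex containing that point. So a subgroup of index at most $n$ fixes a vertex.

Otherwise $H$ preserves a nonempty subset $Y$ of the boundary of an apartment,
namely a point at infinity or the boundary of a flat of positive dimension. For
each point of $Y$, take the vertices of the smallest simplex containing it. This
gives a nonempty $H$-invariant set of at most $2^n$ proper nonzero subspaces. A
subgroup of index at most $2^n$ preserves one of them, say $W$, of dimension $r$.
Induction applied to $W$ and $V/W$ proves the claim, because
$n+r^2+(n-r)^2\leq n^2$.

Now take $V=\widehat E^{\,n}$, and let $H_1$ be the core in $H$ of the subgroup
given by the claim. It acts on each set $\{L_i\mathfrak m^j\}_{j\in\Z}$ by
translating $j$. Hence $[H_1,H_1]$ preserves each $L_i$. Let $\psi$ be its action
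on the $\overline E$-space $\bigoplus_iL_i/L_i\mathfrak m$.

Let $g\in\ker\psi$. In a basis of $V$ that lifts bases of the $L_i$, the matrix
of $g-1$ is block triangular, with diagonal blocks over $\mathfrak m$. Multiply
the basis vectors of each block by a suitable power of a uniformizer. The
diagonal blocks remain over $\mathfrak m$, and the other blocks can be brought
into $\mathfrak m$ as well. Therefore $(g-1)^j\to0$.
\end{proof}

\subsection{Topologically unipotent groups}

\begin{lem}\label{lem:linear}
Let $L$ be an algebraically closed field of characteristic $p>0$ with a
non-archimedean absolute value. Let $K\leq\GL_N(L)$ be irreducible and virtually
solvable, and suppose that $|\mu-1|<1$ for every eigenvalue $\mu$ of every
element of $K$. Then $N=p^a$ for some $a\geq 0$, and $K^{(a+1)}=1$.
\end{lem}

\begin{proof}
The identity component $T$ of the Zariski closure of $K$ is solvable. Its
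unipotent radical is trivial by irreducibility, so $T$ is a torus. For $g\in K$,
some power $u=g^{p^s}$ is diagonalizable. The group $\{\mu\colon|\mu-1|<1\}$ is
torsion-free in characteristic $p$. So the eigenvalues of $u$ generate a
torsion-free group, and the Zariski closure of $\langle u\rangle$ is connected.
Hence $u\in T$, and $A=K\cap T$ is an abelian normal subgroup of $p$-power index
in $K$.

We prove the conclusion, by induction on $N$, for every irreducible group $K$
with such a subgroup $A$. The case $N=1$ is clear. If $N>1$, then $K$ is not
abelian, and $A$ lies in a noncentral abelian normal subgroup $B$. Indeed, take
$B=A$ if $A$ is not central. Otherwise $K$ is nilpotent, and we adjoin to its
center a noncentral element of the second center.

There are at least two weight spaces of $B$, and the finite $p$-group $K/B$
permutes them transitively. The stabilizer of one of them lies in a normal
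subgroup $K_1$ of index $p$ in $K$. Thus $L^N$ is induced from $K_1$, and is a
direct sum of $p$ irreducible $K_1$-modules of dimension $N/p$. By induction,
$N/p=p^{a-1}$ for some $a\geq1$, and $K_1^{(a)}$ acts trivially on each summand.
So $K^{(a+1)}\subseteq K_1^{(a)}=1$.
\end{proof}

Suppose that $\cha E=p>0$, and let $e\geq0$ be an integer. We call $\upsilon$
\emph{$e$-admissible} if every finite subset of $E$ lies in a subring $R$ that
has a continuous homomorphism
$$\rho\colon R\to M_N(L),\qquad p^{e+1}\nmid N,$$
for some field $L$ with a non-archimedean absolute value.

\begin{prop}\label{prop:unipotent}
Let $\upsilon$ be $e$-admissible, and let $K\leq\GL_n(E)$ be a virtually solvable
group of topologically unipotent matrices. Then $K^{(e+2n)}=1$.
\end{prop}

\begin{proof}
We may assume that $K$ is finitely generated. Put $K$ in block triangular form
with irreducible diagonal blocks. These blocks inherit the hypotheses, and the
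block unitriangular group has derived length at most $n$. So it suffices to prove
that $K^{(e+n)}=1$ when $V=E^n$ has no proper nonzero $K$-invariant subspace.
Assume this, and suppose that $1\neq g\in K^{(e+n)}$.

\smallskip
{\underline{Step~1:}} An auxiliary ring.

We apply homomorphisms to matrices entrywise. Let $C$ be the set of
$x\in M_n(E)$ for which there is a finite set $S\subseteq E$ with the following
property: for every subring $R\supseteq S$ of $E$, we have
$K\cup\{x\}\subseteq M_n(R)$, and $\rho(x)$ lies in the $L$-span of $\rho(K)$ for
every field $L$ and every homomorphism $\rho\colon R\to M_N(L)$. Then $C$ is a
subring of $M_n(E)$. It contains $K$, since $K$ is finitely generated.

By Fitting's lemma, each $x\in M_n(E)$ has a Drazin inverse, that is, a matrix
$x^\#$ with
$$xx^\#=x^\#x,\qquad x^\#xx^\#=x^\#,\qquad x^{n+1}x^\#=x^n.$$
These equations are preserved by any $\rho$ defined on the entries of $x$ and
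$x^\#$. Over a field they force $\rho(x^\#)$ to be the Drazin inverse of
$\rho(x)$, which is a polynomial in $\rho(x)$. Hence $x\in C$ implies
$x^\#\in C$.

\smallskip
{\underline{Step~2:}} The ideal $I$ of $C$ generated by $g-1$ contains $1$.

If $J$ is a nonzero ideal of $C$, then $JV$ is a nonzero $K$-invariant subspace,
so $JV=V$. Therefore a product of nonzero ideals of $C$ is nonzero.

Let $f\in I$ be an idempotent of maximal rank, possibly $0$. For
$y\in(1-f)I(1-f)$, the idempotent $yy^\#$ lies in $I$ and is orthogonal to $f$.
By maximality $yy^\#=0$, and so $y^n=0$. By Levitzki's theorem, a
multiplicatively closed set of nilpotent matrices over a division ring is
nilpotent \cite[Part~II]{Kaplansky}. Thus $(1-f)I(1-f)$ is nilpotent, and hence
so is the ideal $I(1-f)I=I\cdot C(1-f)C\cdot I$. Since $I\neq0$, this forces
$f=1$.

\smallskip
{\underline{Step~3:}} Conclusion.

Write $1=\sum_ix_i(g-1)y_i$ with $x_i,y_i\in C$. By admissibility there is a
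continuous $\rho\colon R\to M_N(L)$, with $p^{e+1}\nmid N$, such that all
$\rho(x_i)$ and $\rho(y_i)$ are defined and lie in the span of $\rho(K)$.
Extending the absolute value, we may take $L$ algebraically closed. For $u\in K$,
continuity gives $(\rho(u)-1)^j\to0$. So the eigenvalues $\mu$ of $\rho(u)$
satisfy $|\mu-1|<1$.

As $p^n\nmid n$, we have $p^{e+n}\nmid nN$. Hence the $K$-module $L^{nN}$ has a
composition factor $W$ whose dimension is not divisible by $p^{e+n}$. By
Lemma~\ref{lem:linear}, $K^{(e+n)}$ acts trivially on $W$. Then
$1=\sum_i\rho(x_i)(\rho(g)-1)\rho(y_i)$ acts as zero on $W$, a contradiction.
\end{proof}

\subsection{The uniform bound}

Define classes $\mathcal T(h,e)$ of division rings recursively. The class
$\mathcal T(0,e)$ consists of the fields of positive characteristic. For
$h\geq1$, the class $\mathcal T(h,e)$ consists of the members of
$\mathcal T(h-1,e)$, together with the division rings $E$ of positive
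characteristic that have a nontrivial $e$-admissible valuation with
$\overline E\in\mathcal T(h-1,e)$. The characteristic is allowed to vary within
a class.

\begin{theo}\label{theo:uniform}
The members of $\mathcal T(h,e)$ that satisfy {\rm(T)} form a uniform class.
\end{theo}

\begin{proof}
Let $E\in\mathcal T(h,e)$, and let $H\leq\GL_n(E)$ be virtually solvable. It
suffices to find
\begin{itemize}
\item a chain $H=H_0\trianglerighteq\dotsb\trianglerighteq H_{2h}$ whose factors
are abelian or of order at most $(2^{n^2})!$, and
\item a homomorphism $H_{2h}\to\GL_n(F)$, with $F$ a field of characteristic
$\cha E$, whose kernel is solvable of derived length at most $h(e+2n)$.
\end{itemize}
We use induction on $h$. There is nothing to prove if $h=0$ or
$E\in\mathcal T(h-1,e)$. Otherwise take $H_1$ and $\psi$ from
Proposition~\ref{prop:reduction}, and put $H_2=[H_1,H_1]$. By
Proposition~\ref{prop:unipotent}, $\ker\psi$ has derived length at most $e+2n$.
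The group $\psi(H_2)\leq\GL_n(\overline E)$ is virtually solvable, so induction
provides a chain and a homomorphism for it. Pull both back along $\psi$.
\end{proof}

\section{When the division ring is generated by a polycyclic group}
\label{sec:polycyclic}

\subsection{Background on polycyclic groups}

Our reference is \cite{Segal}. Let $\ell$ be a prime and $\Z_\ell$ the ring of
$\ell$-adic integers. We call a group $\Gamma$ \emph{$\ell$-split} if it has a
finite series of normal subgroups in which each factor $A$ is finitely generated
abelian and admits homomorphisms
\begin{equation}\label{eq:split}
\lambda\colon A\hookrightarrow(\Z_\ell,+),\qquad
\alpha\colon\Gamma\to1+\ell\Z_\ell,
\end{equation}
with $\lambda$ injective and $\lambda(gag^{-1})=\alpha(g)\lambda(a)$ for all
$g\in\Gamma$, $a\in A$. Such a group is poly-$\Z$. Its subgroups are
$\ell$-split, and so are its quotients by the terms of the series.

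\begin{lem}\label{lem:split}
For infinitely many primes $\ell$, a given polycyclic-by-finite group $\Gamma$
has an $\ell$-split subgroup of finite index.
\end{lem}

\begin{proof}
After passing to finite index, $\Gamma$ has a series of normal subgroups with
free abelian factors $A$. By the Lie--Kolchin--Mal'cev theorem, we may also
assume that $\Gamma$ is triangularizable on each $A\otimes\overline\Q$. Refine
the series so that each factor $A$ is free abelian and $A\otimes\Q$ is a simple
$\Q\Gamma$-module. The group $[\Gamma,\Gamma]$ has nonzero fixed vectors in this
module, so it acts trivially. Thus $A\otimes\Q$ can be identified with a number
field $K_A$, on which $\Gamma$ acts through multiplication by algebraic units.

Infinitely many primes $\ell$ split completely in all the $K_A$. For such $\ell$,
an embedding $K_A\to\Q_\ell$ gives a homomorphism
$\alpha\colon\Gamma\to\Z_\ell^\times$ and, after scaling, an injection
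$\lambda\colon A\to\Z_\ell$. Pass to the subgroup on which every $\alpha$ is
congruent to $1$ modulo $\ell$.
\end{proof}

An ideal $P$ of a group algebra $k\Gamma$ is \emph{faithful} if $g-1\notin P$ for
all $g\in\Gamma\setminus\{1\}$. The subgroup of elements of $\Gamma$ with
finitely many conjugates is denoted by $\Delta(\Gamma)$.

\begin{theo}[{\cite[Theorems~C1 and~C2]{Roseblade}}]\label{theo:Roseblade}
Every polycyclic-by-finite group has a subgroup $\Gamma_0$ of finite index such
that, for every field $k$, each faithful prime ideal $P$ of $k\Gamma_0$ satisfies
$P=(P\cap k\Delta(\Gamma_0))\,k\Gamma_0$. \qed
\end{theo}

\subsection{Crossed products over finite fields}

Fix a prime $\ell$. Let $\mathcal P_h$ be the class of division rings
$\Frac(F*\Gamma)$ such that
\begin{itemize}
\item $F$ is a finite field of some characteristic $p\neq\ell$;
\item $\Gamma$ is $\ell$-split of Hirsch length at most $h$;
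\item the image of $\Gamma$ in $\Aut(F)$ has order prime to $p$.
\end{itemize}

\begin{lem}\label{lem:descent}
Let $E=\Frac(F*\Gamma)\in\mathcal P_h$, with $\Gamma\neq1$ and $\cha F=p$. Then
$E$ has finite dimension prime to $p$ over a division subring $E'$ that is
approximated by $\mathcal P_{h-1}$.
\end{lem}

\begin{proof}
Let $A\neq1$ be the lowest nontrivial term of the series of $\Gamma$, with maps
$\lambda,\alpha$ as in \eqref{eq:split}. Put $q=|F|$. The closure $U$ of
$\langle q\rangle$ in $\Z_\ell^\times$ is infinite, so it contains
$1+\ell^s\Z_\ell$ for some $s\geq1$.

\smallskip
{\underline{Step~1:}} The subring $E'$.

Let $\widetilde\Gamma$ be the group of nonzero homogeneous elements of
$F*\Gamma$. It has the normal subgroup $F^\times$ with quotient $\Gamma$. So it
is polycyclic, and hence residually finite. Choose a finite quotient of
$\widetilde\Gamma$ in which $F^\times$ embeds, and through which both the action
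on $F$ and the reduction of $\alpha$ modulo $\ell^s$ factor. Let
$\Sigma\leq\widetilde\Gamma$ be the preimage of a Sylow $p$-subgroup of this
quotient.

The group $F^\times$, the image of $\Gamma$ in $\Aut(F)$, and
$(1+\ell\Z_\ell)/(1+\ell^s\Z_\ell)$ all have order prime to $p$. Hence
$\Sigma\cap F^\times=1$, the group $\Sigma$ centralizes $F$, and
$\alpha(\Sigma)\subseteq U$. We identify $\Sigma$ with its image in $\Gamma$,
which has index prime to $p$. The subring generated by $F$ and $\Sigma$ is the
ordinary group algebra $F\Sigma$. Put $E'=\Frac(F\Sigma)$. The dimension of $E$
over $E'$ is $[\Gamma:\Sigma]$.

\smallskip
{\underline{Step~2:}} Invariant maximal ideals.

Put $B=\Sigma\cap A$. Then $\Sigma/B$ embeds in $\Gamma/A$, so it is $\ell$-split
of Hirsch length at most $h-1$. For $j\geq1$, let $\zeta_j$ be a primitive
$\ell^j$-th root of unity over $F$, and define an $F$-algebra homomorphism
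$$\chi_j\colon FB\to F(\zeta_j),\qquad b\mapsto\zeta_j^{\lambda(b)}.$$
Its image is a finite field $F_j$, and its kernel is a maximal ideal $\n_j$. For
$g\in\Sigma$ there is $i\geq0$ with $\alpha(g)\equiv q^i \pmod{\ell^j}$. Then
$\chi_j(gfg^{-1})=\chi_j(f)^{q^i}$ for all $f\in FB$. Hence $\n_j$ is
$\Sigma$-invariant. The action of $g$ on $F_j$ depends only on $\alpha(g)$ modulo
$\ell^j$, so $\Sigma$ acts on $F_j$ through an $\ell$-group. Therefore
$$F\Sigma/\n_jF\Sigma=F_j*(\Sigma/B)$$
has its division ring of fractions in $\mathcal P_{h-1}$.

\smallskip
{\underline{Step~3:}} A nonzero $f=\sum_bc_bb\in FB$ lies in only finitely many
$\n_j$.

Suppose that $\chi_j(f)=0$. For each $m\geq0$, the integer $1+\ell^sm$ is
congruent to a power of $q$ modulo $\ell^j$. Applying that power of Frobenius
gives
$$\sum_bc_b\,\zeta_j^{\lambda(b)}\bigl(\zeta_j^{\ell^s\lambda(b)}\bigr)^m=0
\qquad(m\geq0).$$
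Since $\lambda$ is injective, the elements $\zeta_j^{\ell^s\lambda(b)}$, for $b$
in the support of $f$, are pairwise distinct when $j$ is large. For such $j$ the
equations contradict the invertibility of a Vandermonde matrix.

\smallskip
Now take finitely many elements of $E'$, written as fractions over $F\Sigma$. By
Step~3, no denominator lies in $\n_jF\Sigma$ when $j$ is large. The Laurent
polynomial ring $FB$ is regular. So Lemma~\ref{lem:specialization}, applied to
$F\Sigma=FB*(\Sigma/B)$, gives the required specialization.
\end{proof}

\begin{prop}\label{prop:Ph}
Let $E\in\mathcal P_h$ have characteristic $p$.
\begin{enumerate}[\rm(1)]
\item Every finite subset of $E$ lies in a subring that has a homomorphism to
$M_N(L)$, for some field $L$ and some $N$ prime to $p$.
\item $E\in\mathcal T(h,0)$.
\item $E$ satisfies {\rm(T)}.
\end{enumerate}
Consequently, the class $\mathcal P_h$ is uniform.
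\end{prop}

\begin{proof}
The last assertion follows from (2), (3) and Theorem~\ref{theo:uniform}. We argue
by induction on $h$. Write $E=\Frac(F*\Gamma)$. If $\Gamma=1$, then $E$ is a
finite field and everything is clear. Otherwise take $E'$ from
Lemma~\ref{lem:descent}, and embed $E$ in $M_m(E')$ with $p\nmid m$.

(1) Let $S\subseteq E$ be finite. The entries of the elements of $S$ lie in the
domain of a specialization $\varphi$ from $E'$ to some
$E''\in\mathcal P_{h-1}$, which again has characteristic $p$. By induction, their
images lie in a subring $R''$ of $E''$ with a representation of degree $N$ prime
to $p$. The subring $E\cap M_m(\varphi^{-1}(R''))$ contains $S$ and has a
representation of degree $mN$.

(2) Choose $\Gamma_1\trianglelefteq\Gamma$ with $\Gamma/\Gamma_1\cong\Z$, and a
homogeneous unit $t$ of $F*\Gamma$ whose degree generates this quotient. Put
$E_1=\Frac(F*\Gamma_1)\in\mathcal P_{h-1}$, and let $\sigma$ be conjugation by
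$t$. Then $E=\Frac E_1[t;\sigma]$ embeds in $E_1((t;\sigma))$. The $t$-adic
valuation of $E$ has residue ring $E_1$, which is in $\mathcal T(h-1,0)$ by
induction. We show that this valuation is $0$-admissible.

Write the elements of a finite set $S\subseteq E$ as $ab^{-1}$, with
$a\in E_1[t^{\pm1};\sigma]$ and $b\in1+tE_1[t;\sigma]$. By (1), there is a
subring $R_0$ of $E$, containing $t^{\pm1}$ and the coefficients of all these $a$
and $b$, with a homomorphism $\pi\colon R_0\to M_N(L)$ where $p\nmid N$. The ring
$R_1=R_0\cap E_1$ satisfies $\sigma(R_1)=R_1$. Expanding each $b^{-1}$ as a
geometric series shows that $S\subseteq R=E\cap R_1((t;\sigma))$. For a central
indeterminate $\tau$, define
$$\rho\colon R\to M_N\bigl(L((\tau))\bigr),\qquad
\sum_ic_it^i\mapsto\sum_i\pi(c_it^i)\,\tau^i.$$
This is a ring homomorphism. It does not decrease the order of a series, so it is
continuous.

(3) By induction, $\mathcal P_{h-1}$ is uniform. So $E'$ satisfies (T) by
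Theorem~\ref{theo:transfer}, and then $E$ does by \eqref{eq:index}.
\end{proof}

\subsection{Arbitrary ground fields}

\begin{prop}\label{prop:polycyclic}
Let $D$ be a division $k$-algebra generated by $k$ and a polycyclic-by-finite
group $\Gamma\leq D^\times$. Then $D$ has finite dimension over a division
subring $D'$ that is approximated by a uniform class.
\end{prop}

\begin{proof}
For $H\leq\Gamma$, let $k[H]$ denote the $k$-span of $H$ in $D$. Take
$\Gamma_0\leq\Gamma$ from Theorem~\ref{theo:Roseblade}, and put
$\Delta=\Delta(\Gamma_0)$. The kernel of $k\Gamma_0\to D$ is a faithful prime
ideal. So elements of $\Gamma_0$ in distinct cosets of $\Delta$ are linearly
independent over $k[\Delta]$.

As $\Delta$ is finitely generated, its centralizer has finite index in
$\Gamma_0$. Using Lemma~\ref{lem:split}, choose a prime $\ell\neq\cha k$ and a
subgroup $\Gamma_1\leq\Gamma_0$, normal and of finite index in $\Gamma$, such
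that $\Gamma_1$ centralizes $\Delta$ and has $\ell$-split image in
$\Gamma_0/\Delta$. Then $Z=\Gamma_1\cap\Delta$ is central in $\Gamma_1$, the
group $\Gamma_1/Z$ is $\ell$-split, and $k[\Gamma_1]=k[Z]*(\Gamma_1/Z)$ is a
crossed product with trivial action.

Put $D'=\Frac k[\Gamma_1]\subseteq D$. Since $\Gamma$ normalizes $D'$, the sum
$\sum_{g\in\Gamma}gD'$ is a subring of $D$ of finite dimension over $D'$. It is
therefore a division ring, and it equals $D$.

Take finitely many elements of $D'$, written as fractions over
$k[Z]*(\Gamma_1/Z)$. Let $\Lambda$ be the subring of the field $\Frac k[Z]$
generated by $Z$, by $\ell^{-1}$, and by the nonzero coefficients of the
numerators and denominators together with their inverses. It is a finitely
generated domain. Its regular locus is open and nonempty, and so contains a
maximal ideal $\n$. The field $\Lambda/\n$ is finite, of characteristic different
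from $\ell$. No denominator vanishes modulo $\n$, because its nonzero
coefficients are units of $\Lambda$.

Apply Lemma~\ref{lem:specialization} to $\Lambda*(\Gamma_1/Z)\subseteq D'$. We
find that $D'$ is approximated by $\mathcal P_h$, where $h$ is the Hirsch length
of $\Gamma$. This class is uniform by Proposition~\ref{prop:Ph}.
\end{proof}

\section{When the division ring comes from a Lie algebra}\label{sec:Lie}

Here one specialization already reaches a finite-dimensional division algebra.
Its dimension is a power of $p$, with exponent bounded independently of $p$.

\begin{prop}\label{prop:Lie}
Let $\g$ be a Lie algebra of finite dimension $d\geq1$ over a field $k$. Then
$\Frac U(\g)$ is approximated by a uniform class.
\end{prop}

\begin{proof}
Let $\mathcal L_d$ be the class of division rings $\Frac U(\mathfrak h)$, where
$\mathfrak h$ is a $d$-dimensional Lie algebra over a finite field.

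Fix a basis of $\g$, and take finitely many fractions over $U(\g)$. Let
$\Lambda\subseteq k$ be the subring generated by the structure constants, and by
the nonzero Poincar\'e--Birkhoff--Witt coefficients of the numerators and
denominators together with their inverses. Choose a maximal ideal $\n$ with
$\Lambda_\n$ regular, as in the previous proof. Then
Lemma~\ref{lem:specialization}(2) shows that $\Frac U(\g)$ is approximated by
$\mathcal L_d$. By Theorem~\ref{theo:uniform}, it remains to prove that each
$E\in\mathcal L_d$ satisfies (T) and lies in $\mathcal T(1,d^2)$.

Write $E=\Frac U(\mathfrak h)$, where $\mathfrak h$ has basis $x_1,\dotsc,x_d$
over a finite field $F$ of characteristic $p$. We recall Jacobson's construction
of central elements \cite[Chapter~VI]{Jacobson}. The algebra $F[\ad x_i]$ has
dimension at most $d$, so the operators $(\ad x_i)^{p^j}$, $0\leq j\leq d$, are
linearly dependent. Hence some monic $p$-polynomial $z_i$ in $x_i$, of degree
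$p^{e_i}$ with $e_i\leq d$, is central in $U(\mathfrak h)$. By the
Poincar\'e--Birkhoff--Witt theorem, $U(\mathfrak h)$ is free of rank
$p^{e_1+\dotsb+e_d}$ over $F[z_1,\dotsc,z_d]$. Thus the dimension $N$ of $E$ over
its center $Z$ divides $p^{d^2}$. In particular, $E$ satisfies (T) by
\eqref{eq:index} and Theorem~\ref{theo:linear}.

The negative of the degree is a valuation on $U(\mathfrak h)$, and it extends to
a valuation $\upsilon$ on $E$. The ring $\gr_\upsilon(E)$ is a localization of
the symmetric algebra of $\mathfrak h$, so $\overline E$ is a field. Also
$\upsilon(z_1)<0$, so $\upsilon$ is nontrivial on $Z$.

The map $\widehat Z\otimes_ZE\to\widehat E$ is injective, because its source is
simple. Its image is dense and finite-dimensional over the complete field
$\widehat Z$, so it is also surjective. The regular representation
$\widehat E\to M_N(\widehat Z)$ is a linear map between finite-dimensional normed
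$\widehat Z$-spaces, and hence continuous. Its restriction to $E$ shows that
$\upsilon$ is $d^2$-admissible.
\end{proof}

\section{The Tits alternative}\label{sec:main}

The \emph{free skew field} on a set $X$ over $k$ is the universal division ring
of fractions of the free algebra $k\langle X\rangle$. We need three facts from
\cite[Chapters~4--6]{Cohn}.
\begin{enumerate}[(i)]
\item The free skew field is obtained by universally inverting the full matrices
over $k\langle X\rangle$. Any finite set of its elements occurs among the entries
of the inverse of one full matrix.
\item Any two division $k$-algebras embed in a common division $k$-algebra.
\item (Specialization lemma) If a division $k$-algebra $T$ has infinite center
and infinite dimension over its center, then each full matrix over
$k\langle X\rangle$ becomes invertible under some substitution $X\to T$.
\end{enumerate}
The next proof uses a linear deformation of the variables, a device that also
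occurs in \cite[Section~3]{KlepVolcic}.

\begin{prop}\label{prop:free}
A free skew field $D$ over $k$ is approximated by a uniform class.
\end{prop}

\begin{proof}
Let $T$ be the division ring of fractions of the group algebra over $k$ of the
discrete Heisenberg group. The class $\{T\}$ is uniform, by
Proposition~\ref{prop:polycyclic}, Theorem~\ref{theo:transfer} and
\eqref{eq:index}. The center of $T$ contains a multiplicative commutator of
infinite order. So the center is infinite and, by taking determinants, $T$ is not
finite-dimensional over it. Let $T'$ be a division $k$-algebra containing $T$ and
$D$, and let $\tau$ be a central indeterminate.

Let $S\subseteq D$ be finite, and let $M$ be a full matrix such that $S$ consists
of entries of $M^{-1}$. Choose $a=(a_x)\in T^X$ with $M(a)$ invertible. Consider
$$k\langle X\rangle\to T'[\tau],\qquad x\mapsto(1-\tau)a_x+\tau x.$$
The image of any full matrix is invertible at $\tau=1$, and hence over
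$T'(\tau)$. So the map extends to an embedding $D\to T'(\tau)$. Let $O$ consist
of the elements of $D$ whose image is integral for the $\tau$-adic valuation and
has residue in $T$. The residue map $O\to T$ is a specialization. Since $M(a)$ is
invertible over $T$, we have $S\subseteq O$.
\end{proof}

\begin{theo}\label{theo:main}
Let $k$ be a field and let $D$ be one of the following.
\begin{enumerate}[\rm(1)]
\item A division $k$-algebra generated, as a division ring, by $k$ and a
polycyclic-by-finite subgroup of $D^\times$.
\item The division ring of fractions of the enveloping algebra of a
finite-dimensional Lie $k$-algebra.
\item A free skew field over $k$.
\end{enumerate}
Let $G$ be a subgroup of $\GL_n(D)$ without noncyclic free subgroups.
\begin{enumerate}[\rm(a)]
\item If $G$ is finitely generated, then $G$ is virtually solvable.
\item If $\cha k=0$, then $G$ is virtually solvable.
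\item If $G$ is solvable, its derived length is bounded in terms of $n$ and $D$.
\end{enumerate}
\end{theo}

\begin{proof}
The case $D=k$ is included in (1). By Propositions~\ref{prop:polycyclic},
\ref{prop:Lie} and~\ref{prop:free}, $D$ has finite dimension $m$ over a division
subring $D'$ that is approximated by a uniform class. Embed $G$ in
$\GL_{nm}(D')$. Theorem~\ref{theo:transfer}(2) gives (a) and (b).

By Theorem~\ref{theo:transfer}(1), $G$ is of type $c$, where $c$ depends only on
$n$ and $D$. A solvable group of type $c$ has derived length at most
$c^2+z(c)+c$, where $z(c)$ is the bound in Theorem~\ref{theo:linear}(2). This
proves (c).
\end{proof}

\begin{coro}
Statements {\rm(a)}, {\rm(b)} and {\rm(c)} remain true when $D$ is replaced by
any of the following $k$-algebras.
\begin{enumerate}[\rm(1)]
\item The group algebra of a polycyclic-by-finite group, or of a free group.
\item The division ring of fractions of a quantum torus.
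\item The division ring of fractions of a Weyl algebra $A_r(k)$, where
$\cha k=0$.
\end{enumerate}
\end{coro}

\begin{proof}
Each of these embeds in a matrix ring over a division ring of
Theorem~\ref{theo:main}. If $\Sigma$ is a poly-$\Z$ subgroup of finite index $m$
in $\Gamma$, then $k\Gamma$ embeds in $M_m(\Frac k\Sigma)$. A free group algebra
embeds in a free skew field. A quantum torus is spanned by a finitely generated
nilpotent group of units. Finally, let $\g$ be the Heisenberg Lie algebra with
basis $x_i,y_i,z$ and $[x_i,y_j]=\delta_{ij}z$. The elements $x_i$ and
$y_iz^{-1}$ generate a copy of $A_r(k)$ in $\Frac U(\g)$.
\end{proof}

\begin{coro}\label{coro:aut}
Let $P$ be a group with a characteristic abelian subgroup $M$ such that
$\Gamma=P/M$ is polycyclic-by-finite and $M$ embeds in a finitely generated free
$\Z\Gamma$-module. Then every subgroup of $\Aut(P)$ is virtually solvable or
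contains a noncyclic free group.
\end{coro}

\begin{proof}
Let $G\leq\Aut(P)$ be small. The group $\Aut(\Gamma)$ is linear over $\Z$
\cite[Chapter~5]{Segal}, so the image of $G$ in it is virtually solvable. The
kernel $G_1$ acts on $M$ by $\Z\Gamma$-module automorphisms.

Let $\Sigma\leq\Gamma$ be poly-$\Z$ of finite index, and put $D=\Frac\Q\Sigma$.
Viewed as a right module, $M$ embeds in the finite-dimensional $D$-space
$M\otimes_{\Z\Sigma}D$. By Theorem~\ref{theo:main}(b), the image of $G_1$ in
$\Aut(M)$ is virtually solvable. The automorphisms of $P$ that act trivially on
both $M$ and $\Gamma$ form an abelian group. Hence $G$ is virtually solvable.
\end{proof}

For example, let $\Phi$ be a free group of finite rank and $R$ a term of its
lower central series. By the Magnus embedding, Corollary~\ref{coro:aut} applies
to the free abelian-by-nilpotent group $\Phi/[R,R]$, with $M=R/[R,R]$.

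\begin{rem}
Case (1) of Theorem~\ref{theo:main} covers every completely prime quotient of a
polycyclic group algebra. Case (2) concerns $U(\g)$ itself. We have not treated
arbitrary completely prime quotients of $U(\g)$, because the proof of
Proposition~\ref{prop:Lie} uses that the associated graded ring is a domain.
\end{rem}

\end{document}
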